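\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hd}{\mathcal{H}_d}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lw}{wd}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\aff}{aff}

\title{Oertel's Conjecture on the Mixed-Integer Volume\\ up to a Doubly Logarithmic Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

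\begin{abstract}
By Gr\"unbaum's inequality, a convex body of any dimension contains a point whose halfspace depth is a constant fraction of its volume. Oertel conjectured that a mixed-integer convex set $S=C\cap(\Z^n\times\R^d)$ contains a point of depth at least $\frac{1}{2^ne}\Hd(S)$, where $\Hd$ is the mixed-integer volume. A Helly type argument gives the fraction $\frac{1}{2^n(d+1)}$, and the conjecture has been verified when the projection of $C$ onto $\R^n$ is large. We prove, with no assumption on the projection, that some $y^\star\in S$ satisfies
\[
\Hd(S\cap H)\ \ge\ \frac{c}{2^n\log\log(n+16)}\,\Hd(S)
\]
for every closed halfspace $H$ containing $y^\star$, where $c>0$ is an absolute constant. The bound does not depend on $d$ and is optimal up to the doubly logarithmic factor. For $n=O(d)$, it determines the first-order information complexity of mixed-integer convex optimization up to a factor $O(\log\log n)$. The proof applies Doignon's theorem on random sublattices, at scales selected with the help of the weak polynomial Freiman--Ruzsa theorem.

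\medskip
\noindent\textbf{Keywords:} mixed-integer convex optimization, centerpoints, halfspace depth, Gr\"unbaum inequality, information complexity
\end{abstract}

\section{Introduction}

The center of gravity method minimizes a convex function by querying a deep point of the current search region and discarding a halfspace through that point~\cite{NY}. Its analysis rests on Gr\"unbaum's inequality~\cite{Grunbaum}, by which each such step removes at least a $1/e$ fraction of the volume. Because this fraction does not deteriorate with the dimension, the method uses an optimal number of queries up to a constant factor.

When $n$ of the variables are integer, the search region is a set $S=C\cap(\Z^n\times\R^d)$ with $C$ convex. Its size $\Hd(S)$ is the total volume of its $d$-dimensional fibers. Oertel~\cite{Oertel} conjectured that some point of $S$ has depth at least $\frac1{2^ne}\Hd(S)$. The example $\{0,1\}^n\times[0,1]^d$ shows that the factor $2^{-n}$ is needed. The conjecture thus says that each integer variable costs a factor of two, while the continuous variables together cost only a constant. It was proposed as the way to close the gap between the upper and lower bounds on the information complexity of mixed-integer convex optimization~\cite{BO,BJKM}.

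The mixed-integer Helly number $2^n(d+1)$~\cite{AW} gives the fraction $\frac1{2^n(d+1)}$ for every finite measure on $\Z^n\times\R^d$~\cite{BO}. Work that exploits the convexity of $C$ has concentrated on sets with a large projection onto $\R^n$. Basu and Oertel~\cite{BO} assumed exponentially large lattice width, and Cristi and Salas~\cite{CS} a Euclidean ball of radius $\Omega(d^2n^{3/2})$. Cheng and Basu~\cite{CB} needed only an $\ell_\infty$ ball of radius $3e(n+d)$. They also showed that a sublinear radius cannot ensure a constant depth fraction, so comparison with Lebesgue measure has a natural limit. At the other extreme, they settled the case of three fibers in $\Z\times\R^2$~\cite{CB3}.

Our main result, Theorem~\ref{thm:main}, applies to every compact convex set $C$ and gives a point of depth
\[
\Omega\Bigl(\frac{1}{2^n\log\log(n+16)}\Bigr)\Hd(S).
\]
This removes the dependence on $d$ and falls short of the conjecture only by a factor $O(\log\log n)$. Corollary~\ref{cor:info} gives the resulting bound on information complexity.

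The proof starts from a set in which every point lies in a halfspace of mass at most one, and bounds the total mass. If a single such halfspace could remove each fiber, then Doignon's theorem~\cite{Doignon} would select $2^n$ halfspaces that remove all fibers. The obstacle is the fibers that resist every single halfspace. We show that these are confined to relatively few parity classes per halfspace, so that a random sublattice nearly avoids them. Passing to the sublattice preserves the masses of halfspaces, provided that these masses are spread over many parity classes. Where they are not, the weak polynomial Freiman--Ruzsa theorem~\cite{GGMT,GMT} supplies low-dimensional structure, and that part of the mass is treated at a smaller scale. Each scale accounts for mass $O(2^n)$, and there are $O(\log\log n)$ scales.

Random sublattices come from the complexity theory of lattice problems~\cite{Khot,DK}. A related random partition is used in~\cite{DLC} to study the depth of lattice points. Our midpoint arguments descend from those of Doignon, Bell and Scarf~\cite{Doignon,Bell,Scarf}.

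Section~\ref{sec:background} states the results, and Section~\ref{sec:tools} develops the basic tools. Section~\ref{sec:resistant} bounds the resistant fibers. Section~\ref{sec:flats} proves a Helly theorem for lattice flats. Section~\ref{sec:proof} combines these to prove the theorem and its corollary.

\section{Background and main results}\label{sec:background}

\subsection{Basic notation}

Let $n,d\ge1$. Points of $\R^{n+d}$ are written $(z,x)$ with $z\in\R^n$ and $x\in\R^d$. The fiber of $A\subseteq\R^{n+d}$ over $z$ is $A_z:=\{x:(z,x)\in A\}$. We write $|T|$ for cardinality and $\dim T$ for affine dimension. A \emph{parity class} is a coset of $2\Z^n$ in $\Z^n$, and a \emph{residue} is a coset of $4\Z^n$. A \emph{symmetric} set is symmetric about the origin. Logarithms are natural, and all implied constants are absolute.

\subsection{Mixed-integer volume and halfspace depth}

Fix a compact convex set $C\subset\R^{n+d}$ and put $S:=C\cap(\Z^n\times\R^d)$. The mixed-integer volume of a measurable set $A$ is $\Hd(A):=\sum_{z\in\Z^n}\vol_d(A_z)$. The depth of $y\in S$ is
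\[
h_S(y):=\inf\{\Hd(S\cap H):\ H\text{ is a closed halfspace containing }y\}.
\]

\begin{conjecture}[Oertel~\cite{Oertel}, in the form stated in~\cite{CS,CB}]\label{conj}
If $\Hd(S)>0$, then some $y\in S$ has $h_S(y)\ge\frac1{2^ne}\Hd(S)$.
\end{conjecture}

We use Helly's theorem and the Brunn--Minkowski inequality~\cite{Schneider}, together with the following published results.
\begin{itemize}
\item[(T1)] A halfspace containing the centroid $g$ of a convex body $Q\subset\R^r$ contains at least a $1/e$ fraction of its volume~\cite{Grunbaum}. Also, $Q-Q\subseteq(r+1)(Q-g)$~\cite{Schneider}.
\item[(T2)] A convex body in $\R^r$ that misses $\Z^r$ has lattice width $O(r^2)$~\cite{KL}.
\item[(T3)] A symmetric convex body $\Gamma\subset\R^r$ contains at least $2^{-r}\vol(\Gamma)$ points of $\Z^r$ (van der Corput; see~\cite{GL}).
\item[(T4)] A log-concave real random variable with standard deviation $\sigma>0$ has density at most $1/\sigma$. It deviates from its mean by more than $t\sigma$ with probability at most $e^{1-t}$. The maximum of an isotropic log-concave density on $\R^q$ lies between $2^{-7q}$ and $2^{8q}q^{q/2}$~\cite[Section~5]{LV}.
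\item[(T5)] If $T\subset\Z^n$ is finite and nonempty and $|T+T|\le\Delta|T|$, then some $T'\subseteq T$ has $|T'|\ge\Delta^{-O(1)}|T|$ and $\dim T'=O(\log\Delta)$~\cite[Theorem~1.3]{GGMT}.
\end{itemize}

\subsection{Main results}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $C\subset\R^{n+d}$ be compact and convex, and suppose that $S=C\cap(\Z^n\times\R^d)$ has $\Hd(S)>0$. Then some $y^\star\in S$ satisfies
\[
h_S(y^\star)\ \ge\ \frac{c}{2^n\log\log(n+16)}\,\Hd(S).
\]
\end{theorem}

Consider now the minimization of a convex function over $C\cap(\Z^n\times\R^d)$, given a separation oracle for $C$ and an oracle for function values and subgradients. As in~\cite{BJKM}, assume that $C\subseteq[-R,R]^{n+d}$, that the fiber of an optimal solution contains an $\ell_\infty$ ball of radius $\rho$, and that the objective is $\ell$-Lipschitz in the $\ell_\infty$ norm on each integer fiber of the box.

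\begin{corollary}\label{cor:info}
Let $R\ge2$, $0<\rho\le1$ and $0<\varepsilon\le\ell$. A deterministic algorithm finds a feasible $\varepsilon$-optimal point with
\[
O\Bigl(2^n(n+d)\,\log\log(n+16)\,\log\frac{\ell R}{\rho\varepsilon}\Bigr)
\]
oracle queries.
\end{corollary}

The lower bound in~\cite{BJKM} is $\Omega\bigl(2^nd\log\frac{\ell R}{\rho\varepsilon}\bigr)$, and the upper bound recorded there is larger by a factor $n+d$. For $n=O(d)$, Corollary~\ref{cor:info} reduces this gap to $O(\log\log(n+16))$.

\section{Cuts, lattice estimates and shapes of fibers}\label{sec:tools}

By (T1), $\sup_Sh_S>0$. We rescale the continuous variables so that $\sup_Sh_S=1/2$. Call an \emph{open} halfspace $H$ \emph{light} if $\Hd(S\cap H)\le1$. Every point of $S$ lies in a light halfspace, obtained by slightly enlarging a closed halfspace of mass less than one.

The function $w(z):=\vol_d(C_z)$ is log-concave and upper semicontinuous on $\R^n$. For $T\subseteq\Z^n$ put $w(T):=\sum_{z\in T}w(z)$, and for a parity class $\chi$ put $\tp(\chi):=\max_{z\in\chi}w(z)$. Theorem~\ref{thm:main} follows from
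\begin{equation}\label{eq:goal}
M:=w(\Z^n)=O\bigl(2^n\log\log(n+16)\bigr).
\end{equation}

\subsection{Cuts}

\begin{lemma}[Cuts]\label{lem:cut}
Let $v\in\Z^n$ and $w(v)\ge\lambda>0$. There are $u_v=O(1+\log(w(v)/\lambda))$ light halfspaces $\{h_l>0\}$, numbers $\alpha_l\ge0$, and an affine function $f$ on $\R^n$ with $f(v)>0$, such that for all $z\in\R^n$ and $t\in\R^{u_v}$,
\begin{equation}\label{eq:cut}
\vol_d\{x\in C_z:\ h_l(z,x)\le t_l\text{ for all }l\}\ge\lambda/4
\quad\Longrightarrow\quad f(z)\le\sum_l\alpha_lt_l .
\end{equation}
\end{lemma}
\begin{proof}
Repeatedly remove a light halfspace containing the centroid of what remains of the fiber over $v$. By (T1), volume less than $\lambda/4$ remains after $u_v$ steps. The pairs $(z,t)$ satisfying the hypothesis of \eqref{eq:cut} form a nonempty closed set, which is convex by Brunn--Minkowski. It is upward closed in $t$ and misses $(v,0)$. Strict separation gives $f$ and $\alpha\ge0$.
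\end{proof}

We fix such data for each $v$ and call it the \emph{cut} $P_v$ at level $\lambda$. A cut $P$ with affine function $f_P$ \emph{covers} $z$ if $f_P(z)>0$. A cut that covers the midpoint of two points covers at least one of them. By \eqref{eq:cut}, the halfspaces of a cut leave volume less than $\lambda/4$ in every covered fiber. Therefore
\begin{equation}\label{eq:cutmass}
w\bigl(\{z\in\Z^n:\ w(z)\ge\lambda,\ P_v\text{ covers }z\}\bigr)\le2u_v .
\end{equation}

\begin{lemma}[Mass in a flat]\label{lem:flatmass}
Let $T\subset\Z^n$ be nonempty, of dimension $r$, with $w\ge\lambda>0$ on $T$. Then $\lambda|T|=O(2^r)$. If $T$ lies in a parity class $\chi$, then moreover
\begin{equation}\label{eq:gap}
\tp(\chi)\le O(4^r)\,\frac{\lambda}{(\lambda|T|)^2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $T_t:=\{z\in\Z^n\cap\aff T:w(z)\ge t\}$, and choose $t>0$ maximizing $t|T_t|$. Then
\[
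\sum_{v\in T_t}\log(w(v)/t)=\int_0^\infty|T_{te^x}|\,dx\le|T_t|.
\]
At least $2^{-r}|T_t|^2$ ordered pairs of points of $T_t$ have the same parity, and their midpoints lie in $T_t$. By \eqref{eq:cutmass} at level $t$, a point $v$ is the midpoint of at most $4u_v/t$ such pairs. Summing over $v$ gives $t|T_t|=O(2^r)$, which proves the first claim.

For the second, let $a\in\chi$ attain $\tp(\chi)$. Apply the first claim to $(a+T)/2$, on which $w\ge\sqrt{\lambda\tp(\chi)}$.
\end{proof}

\subsection{Lattice points in wide bodies}

For a compact convex set $Q\subset\R^r$, let $\lw(Q)$ be its lattice width, the infimum of $\max_Q\varphi-\min_Q\varphi$ over nonzero integer linear forms $\varphi$. The empty set has volume and width $0$. For $r=0$, a point has volume $1$ and width $\infty$, and the lemmas of this subsection are trivial. The first lemma thickens lattice points by a fundamental domain, as in~\cite{CB}.

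\begin{lemma}[Wide bodies]\label{lem:wide}
There is an absolute constant $A_0$ such that every convex body $Q\subset\R^r$ with $\lw(Q)\ge A_0r^4$ has the following properties.
\begin{enumerate}
\item[(i)] $\vol(Q)\ge(\lw(Q)/(A_0r^4))^r$ and $|Q\cap\Z^r|\le2\vol(Q)$.
\item[(ii)] $Q\supseteq z+2\Gamma$ for some $z\in\Z^r$ and some symmetric convex body $\Gamma$ with $\vol(\Gamma)\ge(2r+2)^{-r}\vol(Q)$.
\item[(iii)] $|(Q+B)\cap\Z^r|\ge2^{r-1}\sqrt{\vol(Q)\,|B|}$ for every finite $B\subset\Z^r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g$ be the centroid and put $R:=(Q-Q)/(r+1)\subseteq Q-g$. For $A_0$ large, (T2) shows that every translate of $R/(4r)$ meets $\Z^r$. Hence $R/(4r)$ contains a Borel fundamental domain $\Pi$ of $\Z^r$.

In particular $\vol(Q)\ge1$, and scaling gives the first part of (i). The second part follows from $|Q\cap\Z^r|\le\vol(Q+\Pi)\le(1+\frac1{4r})^r\vol(Q)$. For (ii), take $z\in(g+\Pi)\cap\Z^r$ and $\Gamma=R/4$.

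For (iii), let $B\ne\emptyset$ and $X:=g+(1-\frac1{2r})(Q-g)+B+\Pi$. For each $x\in X$, the set $x+\Pi$ lies in $Q+B$ and contains a lattice point. Thus
\[
|(Q+B)\cap\Z^r|\ge\vol(X)\ge\Bigl(1-\frac1{2r}\Bigr)^r\bigl(\vol(Q)^{1/r}+|B|^{1/r}\bigr)^r\ge2^{r-1}\sqrt{\vol(Q)|B|}.\qedhere
\]
\end{proof}

The next lemma uses the maximal simplex method of~\cite{BKP}.

\begin{lemma}[Quantitative Helly]\label{lem:simplex}
Let $Q\subset\R^r$ be a bounded intersection of finitely many closed convex sets. Then at most $(r+1)^2$ of them have an intersection $Q'$ with $\vol(Q')\le(r+1)^r\vol(Q)$ and $\lw(Q')\le(r+1)\lw(Q)$.
\end{lemma}
\begin{proof}
If $Q$ is empty, use Helly's theorem. Otherwise take a simplex $\Delta$ of maximum volume in the closed $\delta$-neighborhood of $Q$. This neighborhood lies in a translate $\Delta'$ of $-r\Delta$, so $Q$ lies in the interior of $\Delta'$. By Helly's theorem, each of the $r+1$ facet inequalities of $\Delta'$ is implied by at most $r+1$ of the sets. One subfamily works for a sequence $\delta\to0$, and the bounds follow in the limit.
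\end{proof}

Let $L\subseteq\Z^n$ be a coset of a full-rank lattice $L_0$. An \emph{$L$-flat} is the affine hull of a nonempty subset of $L$. Suppose that $Q$ lies in a translate of a rational $r$-dimensional subspace $V$. We define $\vol_L(Q)$ and $\lw_L(Q)$ by identifying $V\cap L_0$ with $\Z^r$. Unless a flat is specified, $V$ is the direction space of $\aff Q$. We omit the subscript when $L=\Z^n$. Note that $\vol_L\le\vol$ and $\lw_L\le\lw$.

\begin{lemma}[Averages]\label{lem:average}
Let the compact convex sets $Q,Q'$ span $r$-dimensional $L$-flats that meet a common coset of $2L_0$ in $L$. Suppose that both have $\lw_L\ge W\ge A_0r^4$. Then $\bar Q:=(Q+Q')/2$ spans an $L$-flat of dimension $r+\delta$ with $0\le\delta\le r$, and
\[
\lw_L(\bar Q)\ge W/2,\qquad \vol_L(\bar Q)\ge4^{-r}\bigl(W/(A_0r^4)\bigr)^\delta\vol_L(Q).
\]
\end{lemma}
\begin{proof}
The affine hull of $\bar Q$ is rational and contains a point of $L$. A nonconstant integer form on it is nonconstant on $Q$ or on $Q'$, which gives the width bound. Project along the direction space of $Q$. The image of $Q'$ has dimension $\delta$, and width at least $W$ in the quotient lattice. Over each of its points, $Q+Q'$ contains a translate of $Q$. Fubini's theorem and Lemma~\ref{lem:wide}(i) give the volume bound.
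\end{proof}

\subsection{Shapes of fibers}

Let $B\subset\R^d$ be a convex body and $h$ an affine function. Let $\sigma_h(B)$ be the standard deviation of $h$ under the uniform distribution on $B$. For $0<\tau\le\vol(B)/8$, let $W_h(B,\tau):=t_+-t_-$, where $B\cap\{h\le t_-\}$ and $B\cap\{h\ge t_+\}$ both have volume $\tau$. Set $W_h:=0$ if $h$ is constant. Both quantities depend only on the linear part of $h$, and $W_h(B,\tau)$ is nondecreasing in $B$ and nonincreasing in $\tau$. By (T4),
\begin{equation}\label{eq:Wsigma}
\tfrac34\sigma_h(B)\le W_h(B,\tau)\le3\sigma_h(B)\log(\vol(B)/\tau).
\end{equation}
Brunn--Minkowski, applied to the pieces at either end, shows that for convex coefficients $\theta_i$,
\begin{equation}\label{eq:Wconcave}
E\supseteq\sum_i\theta_iB_i\quad\Longrightarrow\quad W_h\Bigl(E,\prod_i\tau_i^{\theta_i}\Bigr)\ge\sum_i\theta_iW_h(B_i,\tau_i).
\end{equation}
The following lemma says that a body of moderate volume cannot accommodate a long sequence of very different shapes.

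\begin{lemma}[Separated shapes]\label{lem:shapes}
There is an absolute constant $A_1\ge1$ such that no configuration of the following kind exists for an integer $t\ge A_1$. The convex bodies $E,B_i,B_i'\subset\R^d$, $1\le i\le t$, satisfy
\[
E\supseteq\tfrac14B_i+\tfrac34B_i',\qquad \vol(B_i),\ \vol(B_i')\ge e^{-t}\vol(E),
\]
and nonzero linear forms $h_1,\dots,h_{t-1}$ satisfy $\sigma_{h_i}(B_j)\le t^{-A_1}\sigma_{h_i}(B_i)$ for all $j>i$.
\end{lemma}
\begin{proof}
Take a linear surjection $\R^d\to\R^q$ with kernel $\bigcap_i\ker h_i$, so that $q<t$. Let $\Sigma(B)$ be the covariance matrix of the image of a uniform point of $B$. By \eqref{eq:Wsigma} and \eqref{eq:Wconcave} with $\tau=e^{-t}\vol(E)/8$, we have $\Sigma(B_i),\Sigma(B_i')\preceq t^3\Sigma(E)$.

Put $G_i:=\sum_{j\ge i}\Sigma(B_j)$. Then $G_i\succeq G_{i+1}$, and the two quadratic forms differ by a factor at least $t^{2A_1-1}$ at $h_i$. Hence $\det G_i\ge t^{2A_1-1}\det G_{i+1}$. Since $G_1\preceq t^4\Sigma(E)$,
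\begin{equation}\label{eq:det}
\det\Sigma(E)\ge t^{(2A_1-1)(t-1)-4t}\det\Sigma(B_t).
\end{equation}
Let $\psi(B)$ be the maximum density of the image of Lebesgue measure on $B$. Brunn--Minkowski for sections gives $\psi(E)\ge\psi(B_t)^{1/4}\psi(B_t')^{3/4}$. By (T4), $\psi(B)$ equals $\vol(B)/\sqrt{\det\Sigma(B)}$ up to a factor $t^{O(t)}$. Using $\det\Sigma(B_t')\le t^{3t}\det\Sigma(E)$, we obtain $\det\Sigma(E)\le t^{O(t)}\det\Sigma(B_t)$. This contradicts \eqref{eq:det} when $A_1$ is large.
\end{proof}

\subsection{Windows}\label{sec:windows}

Put $\beta:=1/(200A_1)$. From now on $K$ is an integer that exceeds a sufficiently large absolute constant, and inequalities are asserted for such $K$. Set
\[
u:=K^7,\qquad p:=K^{-\beta},\qquad k:=103pK .
\]
Fix $\lambda\in\{e^{Ki}:i\in\Z\}$. The \emph{window} of $\lambda$ consists of the lattice points with $\lambda\le w<\lambda e^K$. Define
\begin{align*}
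\Omega&:=\{z\in\R^n:\ w(z)\ge\lambda\},\\
N^*&:=\bigl|\{\chi:\ \lambda\le\tp(\chi)<\lambda e^{13K}\}\bigr|,\\
N&:=\bigl|\{\chi:\ \lambda\le\tp(\chi)\le\lambda e^{K^6}\}\bigr|+e^{-K}\,w\bigl(\{z\in\Z^n:\ \lambda\le w(z)\le\lambda e^{K^6}\}\bigr).
\end{align*}
The set $\Omega$ is compact and convex. The numbers $N^*$ and $N$ replace $2^n$ within one window, and they satisfy
\begin{equation}\label{eq:sumN}
\sum_\lambda N^*\le13\cdot2^n,\qquad \sum_\lambda N\le K^6(2^n+e^{-K}M).
\end{equation}
Only windows with $N\ge1$ will be needed, and we assume this.

Call a symmetric compact convex set $\Gamma\subset\R^n$ \emph{large} if it spans a rational subspace of dimension at most $K$ and $\lambda\vol(\Gamma)\ge e^{-K^2}$. For integers $j\ge0$, let
\[
Z_j:=\{z\in\Z^n:\ z+2^{-j}\Gamma\subseteq\Omega\text{ for some large }\Gamma\},\qquad Z:=Z_{K^4}.
\]
For $z\in Z$, let $j(z)$ be the least $j$ with $z\in Z_j$. By convexity, a lattice point of $2^{-i}Z_j+(1-2^{-i})\Omega$ lies in $Z_{j+i}$.

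Let $z\in Z_j$ have parity class $\chi$. By (T3), the set $z+2^{-j}\Gamma$ contains at least $2^{-K(j+2)}e^{-K^2}/\lambda$ points of $\chi$. So \eqref{eq:gap} gives
\begin{equation}\label{eq:Zgap}
\lambda\le w(z)\le\tp(\chi)\le\lambda e^{3K(K+j)}.
\end{equation}
Consequently, $Z$ meets at most $N$ parity classes and $w(Z)\le e^KN$. In what follows, a \emph{cut} means a cut $P_v$ at level $\lambda$ with $v\in Z$. By \eqref{eq:Zgap}, it has at most $u$ halfspaces.

Suppose that $z\in\Z^n$, $\Gamma$ is large and $z+2\Gamma\subseteq\Omega$. Then all lattice points of $z+\Gamma$ lie in $Z_0$. By symmetry, $P_z$ covers at least half of the points of $(z+\Gamma)\cap L$, for every lattice coset $L$ containing $z$.

\begin{lemma}[A crude cover]\label{lem:cover}
There is a family $\cP$ of at most $K^9N$ cuts such that:
\begin{enumerate}
\item[(i)] the points of $Z_{K^2}$ not covered by $\cP$ have total mass at most $e^{-3K^2}N$;
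\item[(ii)] if $z\in\Z^n$, $\Gamma$ is large and $z+2\Gamma\subseteq\Omega$, then $\cP$ covers a point of $z+\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
We choose cuts greedily. Let $J:=K^4$, let $U_j$ be the set of uncovered points of $Z_j$, and put $a_j:=2^{-j}\lambda|U_j|\le2^{-j}e^KN$ for $0\le j\le J$.

Suppose that the largest $a_j$ exceeds $2^{-J}e^KN$. Then its index satisfies $j<J$ and $|U_{j+1}|\le2|U_j|$. At least $|U_j|^2/N$ ordered pairs in $U_j$ have the same parity, and their midpoints lie in $U_{j+1}$. Some $v$ is therefore the midpoint of at least $|U_j|/(2N)$ pairs, and $P_v$ covers at least $|U_j|/(4N)$ points of $U_j$. Adding $P_v$ multiplies $\sum_ja_j$ by at most $1-1/(4N(J+1))$.

The process stops after $O(NJ^2)$ steps. At that time \eqref{eq:Zgap} gives
\[
w(U_{K^2})\le e^{3K(K+K^2)}\,2^{K^2-J}e^KN\le e^{-3K^2}N .
\]
While (ii) fails for some $z$ and $\Gamma$, add $P_z$. By (T3), it covers at least $2^{-K-1}e^{-K^2}/\lambda$ new points of $Z_0$. By (i), this happens at most $N$ times.
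\end{proof}

We fix $\cP$, and let $\cE$ be the set of all halfspaces of its cuts.

\section{A structure theorem for resistant fibers}\label{sec:resistant}

Given a finite family $\cG$ of light halfspaces, put $C':=C\setminus\bigcup\cG$ and $w'(z):=\vol_d(C'_z)$. The set $C'$ is compact and convex. A point $z\in Z_0$ is \emph{resistant} if
\[
w'(z)\ge\lambda/2\quad\text{and}\quad\vol_d\bigl((C'\setminus H)_z\bigr)\ge\lambda/2\ \text{ for every }H\in\cE .
\]
A \emph{cell} is a subset of $Z$ that lies in one parity class and is covered by one cut, not necessarily from $\cP$. This section proves the following statement.

\begin{proposition}\label{prop:resistant}
There are a family $\cG$ of at most $N/K^{10}$ light halfspaces and at most $e^kN$ cells such that every cut covers fewer than $e^{-10K}/\lambda$ resistant points outside these cells.
\end{proposition}

What matters is that $k=O(K^{1-\beta})$ is a smaller power of $K$. The idea is as follows. Take resistant points $a,b$ of the same parity, and suppose that a cut covers $a$ and the midpoint but hardly meets the fiber of $b$. Then either the midpoint is covered with a much smaller relative margin, or the fiber of $a$ is much wider than that of $b$ in the directions of the cut. A potential function makes the first alternative rare. If there are too many cells, then many averages of four points coincide, and the second alternative produces the configuration excluded by Lemma~\ref{lem:shapes}.

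\subsection{A potential function}

For $P\in\cP$ with data $h_l,\alpha_l$, regard $h_l$ as a function of $x$ and define
\[
\sigma_P(z):=\sum_l\alpha_l\sigma_{h_l}(C'_z),\qquad W_P(z,\tau):=\sum_l\alpha_lW_{h_l}(C'_z,\tau).
\]
Put $\eta:=1/(28u)$. Let $z\in Z$ and $\lambda/16\le\tau\le w'(z)/8$. The \emph{margin} $\kappa(z,\tau)$ is $1/2$ if $\cP$ does not cover $z$. Otherwise it is
\[
\kappa(z,\tau):=1+\max\Bigl\{\frac{f_P(z)}{\eta\,W_P(z,\tau)}:\ P\in\cP\text{ covers }z\Bigr\}\in(1,\infty].
\]
The \emph{weight} of $z$ is
\[
\omega(z):=\sup\Bigl\{e^{100K-j(z)}\sqrt{w'(z)\tau}\;\kappa(z,\tau)^{-\sqrt K}:\ \tfrac{\lambda}{16}\le\tau\le\tfrac{w'(z)}8,\ \kappa(z,\tau)\le K^{10}\Bigr\},
\]
where $\sup\emptyset=0$. We extend $\omega$ additively to sets. Since $\omega(z)\le e^{100K-j(z)}2^{\sqrt K}w(z)$, we have $\omega(Z)\le e^{102K}N$. By \eqref{eq:cutmass}, each cell has weight at most $e^{101K}$.

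Say that $P\in\cP$ \emph{touches} $z$ if one of its halfspaces contains more than a $1/(4u)$ fraction of $C'_z$.

\begin{lemma}[Properties of the weight]\label{lem:weight}
Let $z\in Z$.
\begin{enumerate}
\item[(i)] If further halfspaces remove a fraction $\theta$ of $C'_z$, then $\omega(z)$ decreases by at least $\theta\omega(z)/2$.
\item[(ii)] If $w'(z)\ge\lambda/2$ and $P\in\cP$ does not touch $z$, then $f_P(z)\le-\eta W_P(z,w'(z)/8)$.
\item[(iii)] If $z$ is resistant, then $\omega(z)\ge e^{99K}\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The range of $\tau$ shrinks, the margins do not decrease, and $\sqrt{w'(z)}$ is multiplied by $\sqrt{1-\theta}$.

(ii) Put $t_l:=-\sigma_{h_l}(C'_z)/(4u)$. By the density bound in (T4), $h_l>t_l$ on at most a $1/(2u)$ fraction of $C'_z$. So \eqref{eq:cut} gives $f_P(z)\le-\sigma_P(z)/(4u)$. By \eqref{eq:Wsigma}, $W_P(z,w'(z)/8)\le7\sigma_P(z)$.

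(iii) Let $P\in\cP$. By \eqref{eq:Zgap}, each $h_l$ is nonpositive on at least a fraction $e^{-3K^2}/2$ of $C'_z$. Two applications of the tail bound in (T4) show that $h_l>4K^2\sigma_{h_l}(C'_z)$ on at most a $1/(2u)$ fraction. Thus $f_P(z)\le4K^2\sigma_P(z)$ by \eqref{eq:cut}. By \eqref{eq:Wsigma}, $\kappa(z,w'(z)/8)\le K^{10}$, and the claim follows.
\end{proof}

Let $\phi(x):=\min\{x,x^p\}$, an increasing concave function on $[0,\infty)$. Define
\[
\Phi:=\min\Bigl\{\sum_i\phi(\omega(T_i)):\ (T_i)\text{ is a partition of }Z\text{ into cells}\Bigr\}.
\]
Call $C'$ \emph{stable} if no removal of at most $u$ further light halfspaces decreases $\Phi$ by more than $K^{20}\Phi/N$.

\begin{lemma}[Stable sets]\label{lem:stable}
If $C'$ is stable, then $\Phi\le e^kN$.
\end{lemma}

The next three subsections prove this lemma. In them we assume, for a contradiction, that $C'$ is stable and $\Phi>e^kN$.

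\subsection{A regular set of points}

Fix an optimal partition, and let $\xi(z)$ be the maximum of $1$ and the weight of the cell of $z$. Then $\Phi=\sum_z\omega(z)\xi(z)^{p-1}$. The left derivative of $\phi$ at $x$ is at least $p\phi(x)/x$. By concavity, lowering each weight $\omega(z)$ by an amount $\delta_z\in[0,\omega(z)]$ therefore lowers the value of the partition by at least
\begin{equation}\label{eq:decrement}
p\sum_z\delta_z\,\xi(z)^{p-1}.
\end{equation}

The points with $j(z)>K^2$ have total weight at most $N$. By Lemma~\ref{lem:cover}(i), so do the points of $Z_{K^2}$ not covered by $\cP$. Discard these points and those of weight zero. For each remaining $z$, fix a value $\tau(z)$ that attains at least half of the supremum defining $\omega(z)$, and put $\kappa(z):=\kappa(z,\tau(z))$. Sort the points by $j(z)$ and by the dyadic ranges of
\[
w'(z),\qquad \tau(z),\qquad \kappa(z)^{\sqrt K},\qquad \xi(z).
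\]
By \eqref{eq:Zgap} there are $K^{O(1)}$ types. So the points of one type form a set $Y$ that contributes at least $K^{-O(1)}\Phi$ to $\Phi$. Let $\omega_0,w_0,\tau_0,\xi$ be the minima on this set of $\omega,w',\tau(\cdot),\xi(\cdot)$. Each of these functions is within an absolute factor of its minimum on $Y$.

\begin{lemma}[Regularity]\label{lem:regular}
After deleting at most half of $Y$, the following hold with $m:=|Y|/N$, $s:=\xi/\omega_0$, some $D=K^{O(1)}$ with $D\ge4$, and an absolute constant $c_1>0$.
\begin{enumerate}
\item[(i)] Each cut covers at most $Dm$ points of $Y$. Each point of $Y$ is touched by at most $D$ cuts of $\cP$.
\item[(ii)] Each cell contains at most $Ds$ points of $Y$.
\item[(iii)] $\Phi\le D|Y|\xi^p/s$, $s\ge1$ and $m\ge e^{pK}s$.
\item[(iv)] A lattice point $y$ that is the average of four points of $Y$, not necessarily distinct, lies in $Z$ and satisfies $\omega(y)\ge c_1\omega_0\sqrt{w'(y)/w_0}\ge c_1\omega_0$.
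\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose that at most $u$ light halfspaces remove a fraction $\theta_z$ of each fiber $C'_z$. Stability, Lemma~\ref{lem:weight}(i) and \eqref{eq:decrement} give $\sum_{z\in Y}\theta_z\le K^{O(1)}|Y|/N$. A cut removes at least half of the fiber of each point of $Y$ that it covers, and at least a $1/(4u)$ fraction of each fiber that it touches. This proves the first claim. It also shows that an average point of $Y$ is touched by $K^{O(1)}$ cuts of $\cP$. Delete the points touched by more than twice the average.

(ii) Let $T\subseteq Y$ be a nonempty cell. Remove its points from their cells in the optimal partition, and add $T$ as a new part. Optimality and \eqref{eq:decrement} give $\omega(T)^p\ge p\,\omega(T)(2\xi)^{p-1}$. Hence $\omega_0|T|\le2\xi/p^2$.

(iii) The first inequality restates the choice of $Y$, and the second follows from $\xi(z)\ge\omega(z)$. For the third, $m/s\ge\Phi/(DN\xi^p)\ge e^{k-101pK}/D\ge e^{pK}$.

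(iv) We have $j(y)\le j+2$, where $j\le K^2$ is the common value on $Y$. Also $w'(y)\ge w_0$ by log-concavity. Put $\bar\kappa:=\max_Y\kappa(z)$. Each $z\in Y$ satisfies $f_P(z)\le(\bar\kappa-1)\eta W_P(z,\tau_0)$ for all $P\in\cP$. By \eqref{eq:Wconcave}, so does $y$. Hence $\kappa(y,\tau_0)\le\bar\kappa$, and we may use $\tau_0$ in the definition of $\omega(y)$.
\end{proof}

\subsection{Measures on midpoints}

We write $|\pi|$ for the total mass of a measure $\pi$. For a measure $\gamma$ on pairs, $\bar\gamma$ denotes its image under $(a,b)\mapsto(a+b)/2$. Call a measure on $Z$ \emph{diffuse} if it gives mass at most $1$ to each point, at most $s$ to each cell, and at most $m$ to the set covered by each cut.

\begin{lemma}[Midpoint measures]\label{lem:measures}
Let $\pi$ be a measure on $Z$ and let $E\ge1$.
\begin{enumerate}
\item[(i)] If $\pi$ gives mass at most $s$ to each cell, then $\pi(\{z:\omega(z)\ge E\omega_0\pi(z)\})\le D|Y|E^{-p}$.
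\end{enumerate}
Now let $\pi$ be diffuse and supported on $(Y+Y)/2$, and let $E\ge\max\{1,1/c_1\}$.
\begin{enumerate}
\item[(ii)] The residues of $\pi$-mass at least $Es$ have total $\pi$-mass $O(D|Y|E^{-p})$.
\item[(iii)] Suppose that all residues have $\pi$-mass at most $Es$. Let $\gamma$ be a symmetric measure on pairs of the same parity, with marginals at most $\pi$ and with $\gamma(a,b)\le\pi(a)\pi(b)/m$. Then $\bar\gamma/(2E)$ is diffuse.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Restrict $\pi$ to the stated set. For each cell $T$ of the optimal partition, concavity gives
\[
\phi(\omega(T))\ge\phi(E\omega_0\pi(T))\ge\frac{\pi(T)}s\,\phi(E\xi)=\frac{\pi(T)}s\,E^p\xi^p .
\]
Sum over $T$ and use Lemma~\ref{lem:regular}(iii).

(ii) For $a,b$ in a common residue $\varrho$ with $\pi(\varrho)\ge Es$, put $\gamma(a,b):=\pi(a)\pi(b)/(2\pi(\varrho))$. The midpoint of such a pair has the same parity as $a$ and $b$, and a cut covering it covers $a$ or $b$. So $\bar\gamma$ gives mass at most $s$ to each cell. The same reasoning with the cut $P_z$ gives $\bar\gamma(z)\le s\cdot1/(Es)=1/E$. By Lemma~\ref{lem:regular}(iv), $\omega\ge c_1\omega_0$ on the support of $\bar\gamma$. Part (i), with $c_1E$ in place of $E$, now bounds $|\bar\gamma|$, which is half of the mass in question.

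(iii) A cut covers $\bar\gamma$-mass at most $2m$. For a point $z$,
\[
\bar\gamma(z)\le\frac2m\sum_{a\text{ covered by }P_z}\pi(a)\,\pi(2z-a)\le2 .
\]
Finally, $a$ and the parity class of $(a+b)/2$ determine the residue of $b$. So each cell has $\bar\gamma$-mass at most $\frac2m\cdot m\cdot Es$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:stable}}

Put $E_i:=\exp(K^{2i\beta})$ for $1\le i\le6$. Then $E_1^p$ exceeds every fixed power of $K$, and $E_{i+1}^p=E_i^{K^\beta}$.

Call a pair $a,b\in Y$ of the same parity \emph{bad} if some $P\in\cP$ covers one of them and touches the other, or if $\omega((a+b)/2)\ge E_6\omega_0$. By Lemma~\ref{lem:weight}(ii), a cut of $\cP$ that covers a point of $Y$ also touches it. In particular, every pair $(a,a)$ is bad. Say that $a$ \emph{dominates} $b$ via $P\in\cP$ if $P$ covers $a$, $\sigma_P(a)>0$ and $\sigma_P(b)\le K^{-1/3}\sigma_P(a)$.

\medskip\noindent\textbf{Step 1: in a pair that is not bad, one point dominates the other.}
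Let $v:=(a+b)/2$ and $\tau^*:=\sqrt{\tau_0w_0/8}\in[\tau_0,w_0/8]$. If $\cP$ did not cover $v$, then $\omega(v)/\omega_0$ would be at least an absolute constant times $2^{\sqrt K}$, which exceeds $E_6$. So some $P\in\cP$ covers $v$ and attains the maximum in $\kappa(v,\tau^*)$. We may assume that $P$ covers $a$. Then it does not touch $b$.

Put $W_a:=W_P(a,\tau(a))$ and $W_b:=W_P(b,w'(b)/8)$. Here $W_a>0$, because $\kappa(a)$ is finite. The definition of the margin, Lemma~\ref{lem:weight}(ii) and \eqref{eq:Wconcave} give
\[
0<f_P(v)\le\frac\eta2\bigl((\kappa(a)-1)W_a-W_b\bigr),\qquad W_P(v,\tau^*)\ge\frac{W_a+W_b}2 .
\]
Therefore $\kappa(v,\tau^*)\le\kappa(a)/(1+W_b/W_a)$. Using $\tau^*$ in the definition of $\omega(v)$ yields
\[
\Bigl(\frac{w_0}{\tau_0}\Bigr)^{1/4}\Bigl(1+\frac{W_b}{W_a}\Bigr)^{\sqrt K}=O\Bigl(\frac{\omega(v)}{\omega_0}\Bigr)=O(E_6).
\]
Hence $\log(w_0/\tau_0)=O(K^{12\beta})$ and $W_b/W_a=O(K^{12\beta-1/2})$. By \eqref{eq:Wsigma},
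\[
\sigma_P(b)\le O(K^{24\beta-1/2})\,\sigma_P(a)\le K^{-1/3}\sigma_P(a).
\]

\medskip\noindent\textbf{Step 2: groups with few bad pairs.}
The measure that gives mass $1/D$ to each point of $Y$ is diffuse. Remove the residues of mass at least $E_1s$. By Lemma~\ref{lem:measures}(ii), this removes at most $|Y|/8$ points. Split what remains of each parity class into groups of $\lfloor m/8\rfloor$ points, leaving at most $|Y|/8$ points unused in total.

Put $\gamma(a,b):=1/(D^2m)$ for $a,b$ in a common group. Then $|\gamma|\ge|Y|/(16D^2)$, and $\bar\gamma/(2E_1)$ is diffuse by Lemma~\ref{lem:measures}(iii). By Lemma~\ref{lem:measures}(i), the fraction of these pairs whose midpoint has weight at least $E_6\omega_0$ is $O(D^3E_1E_6^{-p})$. By Lemma~\ref{lem:regular}(i)--(iii), the fraction that is bad for the other reason is $O(D^2s/m)=O(D^2e^{-pK})$. Together these fractions are at most $E_5^{-2}$.

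Delete every group in which the fraction of bad pairs exceeds $1/E_5$, and restrict $\gamma$ accordingly. We still have $|\gamma|\ge|Y|/(32D^2)$.

\medskip\noindent\textbf{Step 3: many averages coincide.}
Let $\pi_1$ be the measure $\bar\gamma/(2E_1)$ with the residues of mass at least $E_2s$ removed. By Lemma~\ref{lem:measures}(ii), $|Y|/E_1^2\le|\pi_1|\le|Y|$. For $v,v'$ in a common parity class $\chi$, put
\[
\gamma_2(v,v'):=\frac{\pi_1(v)\pi_1(v')}{m+\pi_1(\chi)}.
\]
Since $Z$ meets at most $N$ parity classes, Cauchy--Schwarz gives $|\gamma_2|\ge|\pi_1|^2/(Nm+|\pi_1|)\ge|Y|/(2E_1^4)$. The measure $\pi_2:=\bar\gamma_2/(2E_2)$ is diffuse, and $|\pi_2|>D|Y|E_3^{-p}$. By Lemma~\ref{lem:measures}(i), some point $y$ of its support has $\omega(y)<E_3\omega_0\pi_2(y)$. Since $\pi_2(y)\le1$, Lemma~\ref{lem:regular}(iv) gives
\begin{equation}\label{eq:y}
w'(y)\le E_3^3\,w_0,\qquad \bar\gamma_2(y)\ge1/E_3 .
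\end{equation}

For $a$ in a remaining group, let $B(a)$ be the set of $b$ in that group with $4y-a-b\in Y+Y$. If $y=(v+v')/2$, then $P_y$ covers $v$ or $v'$. If it covers $v=(a+b)/2$, then it covers $a$ or $b$. Using $\pi_1\le\min\{1,\bar\gamma\}$ and Lemma~\ref{lem:regular}(i), we get
\[
\bar\gamma_2(y)\le\frac4m\sum_{a\text{ covered by }P_y}\frac{|B(a)|}{D^2m}\le\frac{\max_a|B(a)|}m .
\]
Fix $a$ with $|B(a)|\ge m/E_3$.

\medskip\noindent\textbf{Step 4: a sequence of separated shapes.}
The fraction of bad pairs in $B(a)$ is at most $E_3^2/E_5$. Random sampling therefore gives $\lceil E_4\rceil$ distinct points of $B(a)$, no two of which form a bad pair. Among any $q\ge2$ of them, Step~1 provides a point that dominates at least $(q-1)/2$ others. By Lemma~\ref{lem:regular}(i), it dominates at least $q/(4D)$ of them via a single cut. Select this point, pass to those $q/(4D)$ or more points, and repeat.

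Let $t:=\lceil3\log E_3\rceil$. Since $(4D)^t\le E_4$, we obtain $b_1,\dots,b_t\in B(a)$ such that each $b_i$ dominates all later points via one cut. Sum the domination inequalities over $j>i$. Averaging with the coefficients $\alpha_l$ then gives a function $h_i$ from that cut with $\sigma_{h_i}(C'_{b_i})>0$ and
\[
\sum_{j>i}\sigma_{h_i}(C'_{b_j})\le tK^{-1/3}\sigma_{h_i}(C'_{b_i})\le t^{-A_1}\sigma_{h_i}(C'_{b_i}).
\]
The last inequality holds by the choice of $\beta$.

For each $i$, the point $y$ is the average of $b_i$ and three further points of $Y$. Thus $C'_y\supseteq\frac14C'_{b_i}+\frac34B_i'$, where $B_i'$ is the Minkowski average of their three fibers. Both $C'_{b_i}$ and $B_i'$ have volume at least $w_0$, and $w_0\ge e^{-t}w'(y)$ by \eqref{eq:y}. This contradicts Lemma~\ref{lem:shapes}.\qed

\subsection{Proof of Proposition~\ref{prop:resistant}}

Start with $\cG=\emptyset$, so that $\Phi\le e^{102K}N$. While $\Phi>e^kN$, Lemma~\ref{lem:stable} lets us add at most $u$ halfspaces to $\cG$ and multiply $\Phi$ by less than $1-K^{20}/N$. This requires $N>K^{20}$, and it can happen at most $103N/K^{19}$ times.

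At the end, an optimal partition has at most $e^kN$ cells of weight at least $1$. These are the cells of the proposition. The other cells have total weight at most $e^kN$. By Lemma~\ref{lem:weight}(iii), they contain at most $e^{-98K}N/\lambda$ resistant points.

While some cut covers at least $e^{-10K}/\lambda$ of these resistant points, add its halfspaces to $\cG$. The covered points cease to be resistant, and no new resistant points appear. So at most $e^{-88K}N$ cuts are added, and $|\cG|\le u(103K^{-19}+e^{-88K})N\le N/K^{10}$.\qed

\section{A Helly theorem for lattice flats}\label{sec:flats}

Doignon's theorem would cost $2^n$ halfspaces in every window. This section proves a version that pays only for the parity classes counted by $N^*$. Let $L\subseteq\Z^n$ be a coset of a full-rank lattice $L_0$. An \emph{$L$-class} is a coset of $2L_0$ contained in $L$. Let $N_L$ be the number of $L$-classes that lie in parity classes counted by $N^*$.

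\begin{proposition}\label{prop:flats}
Let $U_0\subseteq\Omega$ be compact and convex, and let $\cU$ be a finite family of compact convex subsets of $\R^n$. Suppose that $U_0\cap\bigcap\cU$ contains no set $z+2\Gamma$ with $z\in L$, $\Gamma$ large and $\lambda\vol_L(\Gamma)\ge e^{-6K}$. Then there are at most $12N_L$ members of $\cU$ whose intersection with $U_0$ has fewer than $e^{-4K}/\lambda$ points of $L$ in every flat of dimension at most $K^{1/8}$.
\end{proposition}

We will remove wide sets in order of decreasing dimension. An $r$-dimensional flat costs $(r+1)^2$ members of $\cU$ but occupies $2^r$ classes, so the total cost converges. We first record what the classical proof of Doignon's theorem~\cite{Bell,Scarf} gives.

\begin{lemma}[Local Doignon theorem]\label{lem:doignon}
Let the lattice points of a bounded convex set $U\subset\R^q$ occupy $\nu$ cosets of $2\Z^q$. If a family of convex sets has no common lattice point in $U$, then the same is true of at most $\nu$ of its members.
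\end{lemma}
\begin{proof}
For each lattice point of $U$, choose a member that misses it. Then choose a closed halfspace that contains this point and none of the lattice points of $U$ in that member. Take a minimal subfamily of these halfspaces covering $U\cap\Z^q$. Shrink them by translation, one after another, as far as the covering property allows. Each now has on its boundary a point of $U\cap\Z^q$ that lies in no other. If two of these points were congruent modulo $2$, their midpoint would be uncovered.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flats}]
Put $\Theta:=\exp(K^{3/4})$. Call a compact convex set $Q\subseteq\Omega$ \emph{admissible} if it spans an $L$-flat of dimension $r\le\sqrt K$ and
\begin{equation}\label{eq:admissible}
\lw_L(Q)\ge2^{-r}\Theta,\qquad \lambda\vol_L(Q)\ge e^{-5K}\Theta^{r/2}.
\end{equation}
By Lemma~\ref{lem:wide}(ii) and (T3), such a set contains at least $(8r+8)^{-r}\vol_L(Q)$ points of each of the $2^r$ $L$-classes that meet its flat. Lemma~\ref{lem:flatmass} then gives $r\le11K^{1/4}$, and \eqref{eq:gap} shows that all these classes are counted by $N_L$. We need two further observations.
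\begin{enumerate}
\item[(a)] Suppose that two admissible sets of dimension $r$ have nonparallel flats that meet a common $L$-class. By Lemma~\ref{lem:average}, their average is admissible and has larger dimension.
\item[(b)] For each $L$-flat $F$ of dimension $r\le\sqrt K$, there is a subfamily $\cU_F$ of at most $(r+1)^2$ members such that $F\cap U_0\cap\bigcap\cU_F$, measured in $F$, violates \eqref{eq:admissible}. Otherwise Lemma~\ref{lem:simplex} shows that $F\cap U_0\cap\bigcap\cU$ has width at least $2^{-r}\Theta/(r+1)$ and volume at least $(r+1)^{-r}e^{-5K}/\lambda$. Lemma~\ref{lem:wide}(ii) then contradicts the hypothesis.
\end{enumerate}

Let $U$ be the intersection of $U_0$ with the members selected so far, and suppose that $U$ contains no admissible set of dimension greater than $r$. For a rational $r$-dimensional subspace $V$ and a compact convex set $U'$, let $U'_V\subseteq\R^n/V$ consist of the cosets of $V$ whose intersection with $U'$ satisfies \eqref{eq:admissible}. This set is bounded. It is convex by Brunn--Minkowski and the concavity of lattice width under Minkowski combinations.

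Suppose that the points of $L/V$ in $U_V$ occupy $\nu_V$ classes modulo $2$. Each of these classes is the image of $2^r$ $L$-classes, all counted by $N_L$. By (a), different subspaces $V$ use disjoint sets of $L$-classes. Hence $\sum_V\nu_V\le2^{-r}N_L$.

By (b), the convex sets $(U\cap\bigcap\cU_F)_V$, for $L$-flats $F$ parallel to $V$, have no common point of $L/V$ in $U_V$. By Lemma~\ref{lem:doignon}, at most $\nu_V$ of them suffice. So after selecting at most $(r+1)^22^{-r}N_L$ further members, no admissible set of dimension $r$ remains. Since $\sum_{r\ge0}(r+1)^22^{-r}=12$, descending induction gives at most $12N_L$ members that leave no admissible set.

Suppose that the final set $U$ contains at least $e^{-4K}/\lambda$ points of $L$ in a flat of dimension at most $K^{1/8}$. Among the nonempty subsets $T$ of these points, maximize $|T|(2\Theta)^{-\dim T}$. A hyperplane of $\aff T$ contains at most $|T|/(2\Theta)$ points of $T$. So the convex hull $Q$ of $T$ has $\lw_L(Q)\ge\Theta$. By Lemma~\ref{lem:wide}(i),
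\[
\lambda\vol_L(Q)\ge\tfrac12e^{-4K}(2\Theta)^{-K^{1/8}}\ge e^{-5K}\Theta^{K^{1/8}/2}.
\]
Thus $Q\subseteq U$ is admissible, a contradiction.
\end{proof}

\section{Proof of main results}\label{sec:proof}

We divide the lattice points among $O(\log\log(n+16))$ stages and show that each stage has mass $O(2^n)$, up to a small error.

\subsection{Auxiliary lemmas}

Let $K_0$ be a sufficiently large absolute integer, and put $K_{q+1}:=\lfloor K_q^{1+\beta/2}\rfloor$. We stop at the first $K_q\ge n^2$, so there are $O(\log\log(n+16))$ stages.

A \emph{stratum} of height $i\in\Z$ is the set of points of one parity class with $e^i\le w<e^{i+1}$. At stage $q$, with $K=K_q$, the \emph{score} of a nonempty subset $T$ of such a stratum is
\[
e^i\,|T|\,K^{-10\dim T}.
\]
In each stratum, we repeatedly remove a set of maximum score from the points still present, as long as this score is at least $e^{-K}$. The removed sets are the \emph{bundles} of stage $q$. The remaining points pass to the next stage.

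A bundle $T$ of dimension $r$ satisfies $e^{-K}K^{10r}\le e^i|T|=O(2^r)$ by Lemma~\ref{lem:flatmass}. Hence $r\le K/2$. The bundle lies in a single window, for which $\lambda|T|\ge e^{-2K}$. By \eqref{eq:gap}, its parity class is counted by $N$. In particular, $N\ge1$ for every window that contains a bundle.

\begin{lemma}[Bundles of a given dimension]\label{lem:bundles}
At any stage, the $r$-dimensional bundles in a window have total mass at most $K^{O(1)}2^{-r/2}N$.
\end{lemma}
\begin{proof}
At a cost of a factor $O(K^2)$, we may restrict to the family $\cB$ of such bundles with a fixed height $i$ and with $b\le|T|<2b$ for a fixed $b$. The maximality of the scores has two consequences.

First, the bundles of $\cB$ in one parity class together have fewer than $2b$ points in any $r$-dimensional flat. This follows by comparison with the first of them to be removed.

Second, a hyperplane of $\aff T$ contains at most $K^{-10}|T|$ points of $T$. Put $\theta:=1/(2(r+1)^2)\ge K^{-2}$, and let $\chi$ be the parity class of $T$. If $T'\subseteq T$ and $|T'|\ge\theta|T|$, then the convex hull $Q$ of $T'$ satisfies
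\begin{equation}\label{eq:hull}
\lw_\chi(Q)\ge K^7,\qquad \vol_\chi(Q)\ge|T'|/2,
\end{equation}
where the volume bound comes from Lemma~\ref{lem:wide}(i).

Let the \emph{core} $T^\circ$ be the intersection of the convex hulls of all subsets of $T$ with more than $(1-\theta)|T|$ points. A cut that covers a point of $T^\circ$ covers at least $\theta|T|$ points of $T$. Any $(r+1)^2$ of these hulls share at least half of $T$. So Lemma~\ref{lem:simplex} and \eqref{eq:hull} give $\lw(T^\circ)\ge K^6$ and $\vol(T^\circ)\ge(r+1)^{-r}|T|/4$.

Let $T,T'\in\cB$ have the same parity. By Lemmas~\ref{lem:average} and~\ref{lem:wide}(ii), the set $(T^\circ+T'^\circ)/2\subseteq\Omega$ contains a set $z+2\Gamma$ with $z\in\Z^n$ and $\Gamma$ large. By Lemma~\ref{lem:cover}(ii), some $P\in\cP$ satisfies
\[
\max_{T^\circ}f_P+\max_{T'^\circ}f_P>0 .
\]
If the first term is positive, say that $(T,P)$ \emph{beats} $T'$. By \eqref{eq:cutmass}, at most $|\cP|\cdot2u/(\theta be^i)$ pairs $(T,P)$ beat any bundle.

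Fix a pair $(T,P)$ that beats $\nu\ge1$ bundles. For each bundle $T'$, let $T'_+$ consist of its points with $f_P\ge\max_{T'^\circ}f_P$. By the definition of the core, $|T'_+|\ge\theta|T'|$. Let $Q$ be the convex hull of $T_+$, and let $B$ be the union of the sets $T'_+$ over the beaten bundles. All points of $(Q+B)/2$ are covered by $P$ and have $w\ge e^i$.

Split $B$ into its intersections $B_j$ with the translates of $\aff T$. Then $|B_j|<2b$, and the sets $(Q+B_j)/2$ are disjoint. Apply Lemma~\ref{lem:wide}(iii) in coordinates for the lattice $\chi$. It shows that $(Q+B_j)/2$ contains at least
\[
2^{r-1}\sqrt{\theta b\,|B_j|/2}\ \ge\ 2^{r-2}\sqrt\theta\,|B_j|
\]
points of $\Z^n$. Summing over $j$ and using \eqref{eq:cutmass} gives $2^{r-2}\theta^{3/2}b\nu\le2u/e^i$.

There are at least $|\cB|^2/N$ ordered pairs of bundles of the same parity. Hence $|\cB|^2/N\le K^{O(1)}2^{-r}N/(be^i)^2$, which gives the required bound on $be^i|\cB|$.
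\end{proof}

\begin{lemma}[Spreading over parity classes]\label{lem:spread}
Let $X$ be a union of bundles of a stage $q\ge1$ in one window. For every light halfspace $H$ and every parity class $\chi$,
\[
\sum_{z\in X\cap\chi}\vol_d\bigl((C\cap H)_z\bigr)\le e^{-5k}.
\]
\end{lemma}
\begin{proof}
Let $K':=K_{q-1}\ge K^{1-\beta/2}$. Fix one of the $K$ heights $i$ in the window and an integer $j\ge0$. Let $T$ be the set of $z\in X\cap\chi$ of height $i$ with $e^{i-j}\le\vol_d((C\cap H)_z)<e^{i-j+1}$. Suppose that $T\ne\emptyset$, and write $e^{i-j}|T|=e^{-x}$. Then $x\ge0$, because $H$ is light.

By log-concavity, every point of $(T+T)/2\subset\Z^n$ has a fiber of volume at least $e^{i-j}$ in $C\cap H$. Thus $|T+T|\le e^{j-i}=e^x|T|$. By (T5), some subset of $T$ has score at least $\exp(j-O((x+1)\log K))$ for stage $q-1$. This subset survived that stage, so its score is less than $e^{-K'}$. Hence $x+1\ge(K'+j)/O(\log K)$.

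Summing over $i$ and $j$ bounds the left side by $K^{O(1)}\exp(-K'/O(\log K))$. This is at most $e^{-5k}$, since $k=103K^{1-\beta}$.
\end{proof}

\begin{lemma}[Mass of a window]\label{lem:window}
The bundles of a stage $q\ge1$ in one window have total mass $O(N^*+N/K^{10})$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:bundles}, it suffices to bound $w(X)$, where $X$ is the union of those bundles of dimension at most $K^{1/8}$. Take $\cG$ and the cells from Proposition~\ref{prop:resistant}, and fix a covering cut for each of these cells. Let $\cE^*$ consist of $\cE$, $\cG$ and the halfspaces of these cuts. Then $|\cE^*|\le e^{2k}N$.

Choose $I=2^t\in[e^{2k},2e^{2k}]$ with $t$ an integer. Let $L$ be the set of $z\in\Z^n$ that solve $t$ independent, uniformly random affine equations modulo $2$. Each parity class lies in $L$ with probability $1/I$, and these events are pairwise independent. If $L$ is nonempty, it is a coset of a lattice of index at most $I$, so a parity class contains at most $I$ $L$-classes. Therefore $\mathbb E\,N_L\le N^*$, where $N_\emptyset:=0$.

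For $H\in\cE^*$, put
\[
\mu_L(H):=I\sum_{z\in X\cap L}\vol_d\bigl((C\cap H)_z\bigr).
\]
This variable has mean at most $1$. By Lemma~\ref{lem:spread}, its variance is at most $Ie^{-5k}$. Consequently
\begin{equation}\label{eq:variance}
\mathbb E\sum_{H\in\cE^*}\max\{\mu_L(H)-2,0\}\le|\cE^*|\,Ie^{-5k}\le2e^{-k}N .
\end{equation}

Fix a nonempty $L$. Let $\cP_L$ consist of the cuts of those cells whose parity class lies in $L$. Define
\begin{align*}
U_0&:=\{z\in\Omega:\ w'(z)\ge\lambda/2,\ f_P(z)\le0\text{ for all }P\in\cP_L\},\\
U_H&:=\{z\in\R^n:\ \vol_d((C'\setminus H)_z)\ge\lambda/2\}\qquad(H\in\cE).
\end{align*}
These sets are compact and convex. Suppose that their intersection contains $z+2\Gamma$ with $z\in L$, $\Gamma$ large and $\lambda\vol_L(\Gamma)\ge e^{-6K}$. By (T3), $z+\Gamma$ contains at least $e^{-7K}/\lambda$ points of $L$. They are resistant and lie outside the cells of Proposition~\ref{prop:resistant}, and $P_z$ covers at least half of them. This contradicts that proposition.

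So Proposition~\ref{prop:flats} applies and selects at most $12N_L$ halfspaces from $\cE$. Let $U$ be the resulting intersection. Let $\cE_L\subseteq\cE^*$ consist of the selected halfspaces, $\cG$, and the halfspaces of $\cP_L$; put $\cE_\emptyset:=\emptyset$. Then
\begin{equation}\label{eq:selected}
\mathbb E\,|\cE_L|\le12N^*+\frac N{K^{10}}+\frac{ue^kN}I\le12N^*+\frac{2N}{K^{10}} .
\end{equation}

Each bundle $T\subseteq X$ has at most $e^{-4K}/\lambda\le e^{-2K}|T|$ points in $U\cap L$. Hence $w(X\cap U\cap L)\le e^{1-2K}w(X)$. For every $z\in X\setminus U$, the halfspaces of $\cE_L$ remove at least half of $C_z$. Therefore
\[
I\,w(X\cap L)\le Ie^{1-2K}w(X)+2\sum_{H\in\cE_L}\mu_L(H).
\]
The left side has expectation $w(X)$, and $Ie^{1-2K}\le1/2$. Taking expectations and using \eqref{eq:variance} and \eqref{eq:selected} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

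We prove \eqref{eq:goal}. The implied constants in the preceding lemmas do not depend on $K_0$.

By Lemma~\ref{lem:bundles} and \eqref{eq:sumN}, the bundles of stage $0$ have total mass at most $K_0^{O(1)}(2^n+e^{-K_0}M)$. By Lemma~\ref{lem:window} and \eqref{eq:sumN}, the bundles of a stage $q\ge1$ have total mass $O(2^n+e^{-K_q}M)$.

It remains to bound the points left after the last stage, where $K\ge n^2$. Fix a parity class $\chi$. In each stratum, the remaining points have score less than $e^{-K}$, and hence mass at most $e^{1-K}K^{10n}\le e^{-K/2}$. So the $K$ highest strata contribute $O(1)$. By \eqref{eq:gap}, the stratum of height $i$ has mass $O(2^n)\sqrt{e^i/\tp(\chi)}$. So all lower strata together contribute $O(2^ne^{-K/2})=O(1)$. The remaining points thus have total mass $O(2^n)$.

Adding these estimates gives
\[
M\le K_0^{O(1)}\,2^n+O\bigl(2^n\log\log(n+16)\bigr)+K_0^{O(1)}e^{-K_0}M .
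\]
For a sufficiently large absolute $K_0$, the last term is at most $M/2$. This proves \eqref{eq:goal}. By our normalization, some $y^\star\in S$ has $h_S(y^\star)\ge1/4$, and the theorem follows.\qed

\subsection{Proof of Corollary~\ref{cor:info}}

We run the centerpoint algorithm of~\cite{Oertel,BO}. Start with the mixed-integer points of the box, whose volume is at most $(3R)^n(2R)^d$. In each step, apply Theorem~\ref{thm:main} to the closed convex hull of the remaining mixed-integer points. Taking this hull adds only a set of mixed-integer volume zero. Query the resulting point $y^\star$. Unless $y^\star$ is found to be optimal, the answer gives a closed halfspace through $y^\star$ in which no feasible point improves on the best feasible query so far. Discard this halfspace. The volume is multiplied by at most $1-c/(2^n\log\log(n+16))$.

Contract the ball of radius $\rho$ toward the optimal solution by the factor $\varepsilon/(2\ell R)$. This gives a set of feasible $\varepsilon$-optimal points of volume $(\rho\varepsilon/(\ell R))^d$. After the stated number of queries, the remaining volume is smaller than this, so one of these points has been discarded. The best feasible query is then $\varepsilon$-optimal.\qed

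\section{Conclusion}

Every compact mixed-integer convex set of positive volume has a point whose depth fraction is $\Omega(2^{-n}/\log\log(n+16))$, regardless of the number of continuous variables and of the size of the projection. This does not give the constant in Conjecture~\ref{conj}, and we have not shown that the doubly logarithmic factor is necessary. Within each stage the argument loses only an absolute constant, so the whole loss is the number of stages. That number is governed by the exponent $k=O(K^{1-\beta})$ in Proposition~\ref{prop:resistant}, which is where an improvement of this method would have to begin.

The proof is existential, and Corollary~\ref{cor:info} counts only oracle queries. We have not addressed the running time needed to find a point of this depth, a question raised for large sets in~\cite{CB}.

\end{document}
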